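\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title{Explicit restricted isometries of order $m^{1-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time construction of real $m\times N$ matrices with $m/N\to0$ whose restricted isometry constants of order $s=m^{1-o(1)}$ tend to zero.
The exponent $1$ is optimal, and it improves on the exponent $2/3$ of K\"ummerle and Mixon~\cite{KummerleM:26}.
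The proof uses the polynomial method to build commuting reflections that act on sparse vectors like independent bit flips.
These are fed into a function whose Fourier weight lies far above the amount of independence needed to fool it.
\end{abstract}

\section{Introduction}

Call $x\in\mathbb{C}^N$ \textbf{$s$-sparse} when its support has size at most $s$.
Compressed sensing~\cite{CandesRT:06,Donoho:06} seeks $m\times N$ matrices $A$ with $m<N$ that allow such vectors to be recovered from $Ax$.
The standard sufficient condition is a bound on the \textbf{restricted isometry constant} $\delta_s(A)$, which is the least $\delta$ such that
\[
(1-\delta)\|x\|_2^2\leq\|Ax\|_2^2\leq(1+\delta)\|x\|_2^2
\qquad
\text{for every $s$-sparse $x\in\mathbb{C}^N$.}
\]
When $\delta_{2s}(A)$ is small, $\ell_1$ minimization stably recovers all $s$-sparse vectors~\cite{Candes:08}.
Random matrices have small $\delta_s$ for $s=m/\operatorname{polylog}N$~\cite{CandesT:06,BaraniukDDW:08}, but the property is hard to certify~\cite{BandeiraDMS:13}.
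In 2007, Tao~\cite{Tao:07} asked for comparable matrices that are \textbf{explicit}, which we take to mean computable deterministically in time polynomial in $N$.

Progress on this problem is measured by the exponent $\alpha$ in $s=m^{\alpha-o(1)}$.
Matrices with incoherent columns give $\alpha=1/2$; see for example~\cite{DeVore:07}.
Bourgain, Dilworth, Ford, Konyagin and Kutzarova~\cite{BourgainDFKK:11} passed this square-root bottleneck using additive combinatorics, and the refinement of their method in~\cite{FordKS:22} gives $\alpha\approx1/2+8\cdot10^{-8}$.
The Paley frames, which have $N=2m$, also pass it if one assumes a conjecture on character sums~\cite{BandeiraMM:17}.
Recently, K\"ummerle and Mixon~\cite{KummerleM:26} used incidence geometry to reach $\alpha=2/3$.
They formulate the problem as that of maximizing $\alpha$ over explicit families with
\begin{equation}
\label{eq.goal}
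m\to\infty,\qquad m/N\to0,\qquad \delta_s\to0,\qquad s=m^{\alpha-o(1)},
\end{equation}
and they prove that $2/3$ is the limit of any argument that sees only the absolute values of the entries of $A^*A$.

A parallel line of work keeps $\alpha=1$ and economizes on random bits.
The restricted isometries in~\cite{BandeiraFMM:16,Rao:23} use $s\operatorname{polylog}N$ bits.
Building on H\"ugel, Rauhut and Strohmer~\cite{HugelRS:14}, Clum and Mixon~\cite{ClumM:19} showed that an arbitrarily small power of $s$ suffices, up to logarithmic factors, for recovering one fixed signal.
They asked whether restricted isometries can also be obtained from far fewer than $s$ bits.

In this paper, we achieve \eqref{eq.goal} with the optimal exponent $\alpha=1$ and no randomness.
The task is essentially to find a traceless self-adjoint unitary $M$ such that $\langle x,Mx\rangle$ is small for all $N^{1-\epsilon}$-sparse unit vectors $x$, since $I+M$ is then a Gram matrix of rank $N/2$.
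We proceed in three steps.
First, for a large constant $d$, we build many commuting reflections, each of which multiplies or divides the size of a support by about $N^{2/d}$.
They act like independent bit flips until the support fills the space (Section~3).
Thus we can follow a product of about $\epsilon d/2$ of them on an $N^{1-\epsilon}$-sparse vector, whereas it takes about $d/2$ of them to spread out a $1$-sparse vector.
The second step closes this gap.
The function $\ii^{|z|}$ on $\{0,1\}^\nu$ has its Fourier weight near level $\nu/2$, and yet it is fooled by $(\nu/3)$-wise independence.
Repeated composition makes the ratio between these two levels as large as we like (Section~4).
This handles vectors that are in general position with respect to the reflections involved.
The third step handles all sparse vectors by summing many copies of the composed function with anticommuting coefficients (Section~5).

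Several ingredients have precedents.
Our incidence estimate uses interpolation on jets, as in Ellenberg, Solymosi and Zahl~\cite{EllenbergSZ:16}, Zahl~\cite{Zahl:18}, and Kalev and Ta-Shma~\cite{KalevT:22}, together with a Wronskian count in the manner of Guruswami and Kopparty~\cite{GuruswamiK:16}.
The idea of spreading a vector in stages by local operations appears in work of Indyk~\cite{Indyk:07} and of Guruswami, Lee and Razborov~\cite{GuruswamiLR:10}.
Modular tests under bounded independence are studied in~\cite{BoppanaHLV:16}.

The result is asymptotic, and the quantities that tend to zero do so extremely slowly.
In particular, we do not obtain $s=m/\operatorname{polylog}N$, nor do we reach $N=m^{1+c}$ with $c>0$ fixed.
These stronger forms of Tao's problem remain open.

\section{Main result}

\begin{theorem}[main result]
\label{thm.main}
There is a deterministic algorithm that, on input $N$, runs in time polynomial in $N$ and outputs a matrix $A\in\mathbb{Q}^{m\times N}$ such that, as $N\to\infty$,
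\[
m=o(N)
\qquad\text{and}\qquad
\delta_s(A)=o(1)
\quad\text{for some}\quad
s=N^{1-o(1)}.
\]
\end{theorem}

Throughout, $\|\cdot\|$ denotes the Euclidean norm or the spectral norm, and $[k]:=\{1,\ldots,k\}$.
Implied constants depend only on the parameters that have been declared fixed.
These constants, and the thresholds implicit in the word ``large,'' are all computable from those parameters.
A \textbf{reflection} is a self-adjoint unitary operator.
For commuting operators $X_i$, we write $X_B:=\prod_{i\in B}X_i$.
An operator on one factor of a tensor product is extended by the identity on the others.
The Pauli strings $\sigma_z^{\otimes(j-1)}\otimes\sigma_x\otimes I^{\otimes(k-j)}$ for $j\in[k]$ are traceless, pairwise anticommuting reflections on $\mathbb{C}^{2^k}$, which we call \textbf{Clifford generators}.
If $\Gamma_j$ are Clifford generators and $F_j$ are commuting operators on other tensor factors, then
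\begin{equation}
\label{eq.clifford}
\Big(\sum_j\Gamma_jF_j\Big)^2=\sum_jF_j^2.
\end{equation}

The construction has three layers.
For the first, fix integers $d\geq4$ and $r\geq1$, and let $p$ be a large prime.
Let $\cP$ be the space of polynomials in $\Fp[z]$ of degree less than $d$, and put
\[
v_y:=(z-y)^{d-1}\in\cP,\qquad y\in\Fp.
\]
Any $d$ of these are linearly independent, by the Vandermonde determinant.
A \textbf{multiplier} is an operator on vector-valued functions on $\cP$ that multiplies the Fourier coefficient at each linear functional $\xi\colon\cP\to\Fp$ by a matrix, called its \textbf{symbol} at $\xi$.
Let $U_y$ be the multiplier with scalar symbol $\chi(\xi(v_y))$, where $\chi$ is the Legendre symbol.
Then $U_y$ is a self-adjoint contraction.
By the evaluation of Gauss sums, its $(f,g)$ entry has modulus $p^{-1/2}$ if $f-g$ is a nonzero multiple of $v_y$, and vanishes otherwise.
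For $\Omega\subseteq\Fp$, put
\[
F_\Omega:=|\Omega|^{-1/2}\sum_{y\in\Omega}U_y.
\]
Finally, fix a $C^3$ function $\phi\colon\mathbb{R}\to[0,1]$, piecewise polynomial over $\mathbb{Q}$, that equals $1$ on $[1/2,2]$ and vanishes outside $[1/4,4]$.

\begin{definition}
\label{def.basic}
Put $D:=\lceil\log\log p\rceil$ and $\cW_0:=(\mathbb{C}^{2^D})^{\otimes r}$.
For $i\in[r]$, put $\ell_i:=2-i/(2dr)$, let $\Omega_{i1},\ldots,\Omega_{iD}\subseteq\Fp$ be consecutive disjoint intervals of length $\lceil p^{\ell_i-1}\rceil$, and let $\gamma_{i1},\ldots,\gamma_{iD}$ be Clifford generators on the $i$-th factor of $\cW_0$.
Define
\[
Z_i:=\frac{1}{\sqrt D}\sum_{c=1}^D\gamma_{ic}F_{\Omega_{ic}},
\qquad
V_i:=Z_i^2=\frac1D\sum_{c=1}^DF_{\Omega_{ic}}^2,
\qquad
\Phi:=\prod_{i=1}^r\phi(V_i).
\]
The \textbf{basic reflection} $X_i$ is the multiplier with symbol $Z_i(\xi)/\sqrt{V_i(\xi)}$, taken to be the identity when the scalar $V_i(\xi)$ is zero.
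\end{definition}

The $X_i$ commute with each other, and $\Phi$ commutes with every multiplier.
We write $a\approx b$ if $a-b$ has norm $O(D^{-1/2})$ as $p\to\infty$, and we use $\tilde O$ to hide powers of $\log p$.
The following lemma expresses the independence of the basic reflections on sparse vectors.

\begin{lemma}
\label{lem.decomposition}
Fix a rational $\epsilon\in(0,1)$, integers $d\geq50/\epsilon$ and $r\geq1$, and a finite-dimensional Hilbert space $\cW$.
Let $x\in\ell_2(\cP;\cW_0\otimes\cW)$ be a unit vector supported on at most $p^{(1-\epsilon)d}$ points of $\cP$.
Then there are vectors $x_B$ of norm $O(1)$, indexed by $B\subseteq[r]$ with $|B|\leq d$, such that
\[
\Phi x\approx\sum_BX_Bx_B
\qquad\text{and}\qquad
\langle X_{C'}x_{B'},TX_Cx_B\rangle\approx0.
\]
The second estimate holds for every contraction $T$ on $\cW$ and all distinct $C,C'\subseteq[r]$ with $|C|\leq|B|+\epsilon d/3$ and $|C'|\leq|B'|+\epsilon d/3$.
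\end{lemma}

The second layer may be applied to any commuting reflections, which we call \textbf{inputs}.

\begin{definition}
\label{def.gadget}
Given $L\in\mathbb{N}$ and a positive multiple $n$ of $6$, put $n_j:=n^{2^{L-j}}$ for $0\leq j\leq L$.
A \textbf{gadget} of depth $0$ is an input.
For $j\in[L]$, a gadget of depth $j$ is an operator
\[
\begin{bmatrix}0&W^*\\W&0\end{bmatrix},
\qquad
W:=\prod_{a=1}^{n_j}\frac{I+\ii Y_a}{\sqrt2},
\]
where $Y_1,\ldots,Y_{n_j}$ are disjoint gadgets of depth $j-1$, and the block structure refers to a new \textbf{auxiliary} tensor factor $\mathbb{C}^2$.
Gadgets are \textbf{disjoint} if they share no inputs and no auxiliary factors.
\end{definition}

By induction, gadgets are reflections and disjoint gadgets commute.
A gadget of depth $L$ is a polynomial in its $b:=n_1\cdots n_L$ inputs, with coefficients that act on its auxiliary factors.

One choice of inputs is given by the \textbf{bit flips} $e_C\mapsto e_{C\triangle\{a\}}$ on the space with orthonormal basis $\{e_C\}$ indexed by the subsets of a finite set.
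We say $e_C$ has \textbf{weight} $|C|$, and we extend this grading to tensor products by ignoring the other factors.
For a subset $\cS$ of the unit ball of a Hilbert space, we write $\|T\|_\cS:=\sup_{v,v'\in\cS}|\langle v',Tv\rangle|$.

\begin{lemma}
\label{lem.gadget}
Fix $L,g\in\mathbb{N}$, let $n$ be large, and put $\lambda:=2^{-L}b$, $\zeta:=n^{-1/4}$ and $\eta:=\exp(-n^{1/4})$.
\begin{itemize}
\item[(a)]
Let $Y$ be a gadget of depth $L$ whose inputs are the bit flips on subsets of $[b]$.
Let $\Theta$ project onto weight $0$, and let $\Pi$ project onto the weights in $[(1-\zeta)\lambda,(1+\zeta)\lambda]$.
Then $\|(I-\Pi)Y\Theta\|\leq\eta$.
\item[(b)]
Let $Y_1,\ldots,Y_c$ be disjoint gadgets of depth $L$ with arbitrary inputs $X_a$, where $1\leq c\leq g$.
Let $\cS$ be a subset of the unit ball that is closed under contractions acting on the auxiliary factors.
If $\|X_B\|_\cS\leq e^{-n_0}$ for every nonempty set $B$ of at most $3^{-L}gb$ of these inputs, then $\|Y_1\cdots Y_c\|_\cS\leq\eta$.
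\end{itemize}
\end{lemma}

What matters here is the gap between $2^{-L}$ in (a) and $3^{-L}$ in (b).
The third layer produces our Gram matrix.

\begin{definition}
\label{def.gram}
Given a rational $\epsilon\in(0,1)$, put $\rho:=\lceil\log_2(1/\epsilon)\rceil$ and $\mu:=\lceil10/\epsilon\rceil$, let $L$ be the least integer with $\rho(2/3)^L\leq\epsilon/40$, and put $J:=2^{L+2}\mu$.
Given also $n$, and hence $b$, put
\[
d:=\mu b,
\qquad
k_i:=d^{2^{i+1}}\quad(i\in[\rho J]),
\qquad
r:=b\sum_ik_i.
\]
Use the basic reflections $X_1,\ldots,X_r$ as the inputs of disjoint gadgets $Y_{ij}$ of depth $L$, indexed by $i\in[\rho J]$ and $j\in[k_i]$.
For each $i$, let $\{\Gamma_{ij}\}_{j\in[k_i]}$ be Clifford generators on a new tensor factor.
Let $\cW$ be the tensor product of these new factors and the auxiliary factors.
Split $[\rho J]$ into intervals $H_1,\ldots,H_\rho$ of length $J$, and define operators on $\cK:=\ell_2(\cP;\cW_0\otimes\cW)$ by
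\[
M_i:=\frac{1}{\sqrt{k_i}}\sum_{j=1}^{k_i}\Gamma_{ij}Y_{ij},
\qquad
G:=(I-\Phi^2)+\Phi^2\prod_{a=1}^{\rho}(I+M_{H_a}).
\]
\end{definition}

The $M_i$ are commuting multipliers, and they are reflections by \eqref{eq.clifford}.
The parameters are chosen in the order $\epsilon$, $n$, $p$.

\begin{lemma}
\label{lem.estimate}
There are computable $C_0=C_0(\epsilon)$ and $p_0=p_0(\epsilon,n)$ such that the following holds for $n\geq C_0$ and $p\geq p_0$.
If $x\in\cK$ is a unit vector supported on at most $p^{(1-\epsilon)d}$ points of $\cP$, and $H\subseteq[\rho J]$ has $|H|\geq J$, then
\[
|\langle\Phi x,M_H\Phi x\rangle|\leq C_0/d.
\]
\end{lemma}

Lemmas~\ref{lem.decomposition} and~\ref{lem.gadget} are proved in Sections~3 and~4, and Section~5 combines them to prove Lemma~\ref{lem.estimate}.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
First fix $\epsilon$, and then fix $n\geq C_0$ so that $2^\rho C_0/d\leq\epsilon$.
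Put $w:=\dim(\cW_0\otimes\cW)=\tilde O(1)$, and identify $\cK$ with $\mathbb{C}^{N_p}$, where $N_p:=wp^d$.
Expanding the product shows that $G-I$ is a sum of $2^\rho-1$ operators $\Phi M_H\Phi$ with $|H|\geq J$.
For large $p$, Lemma~\ref{lem.estimate} therefore gives
\begin{equation}
\label{eq.gram}
|\langle x,Gx\rangle-1|\leq\epsilon
\qquad
\text{for every $p^{(1-\epsilon)d}$-sparse unit vector $x\in\mathbb{C}^{N_p}$.}
\end{equation}

Next, we bound the rank of $G$.
The symbol of $\prod_a(I+M_{H_a})$ is $2^\rho$ times an orthogonal projection, and so $G$ is positive semidefinite.
Since Clifford generators are traceless, the symbol of $M_H$ is traceless for $H\neq\emptyset$.
Hence this projection has rank $2^{-\rho}w\leq\epsilon w$.
Call $\xi$ good if $V_i(\xi)\in[1/2,2]$ for every $i$.
In this case $\Phi(\xi)=1$, and $G(\xi)$ has rank at most $\epsilon w$.
For uniformly random $\xi$, the values $\xi(v_y)$ are uniform and $4$-wise independent.
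It follows that for each $i$, the $D$ variables $F_{\Omega_{ic}}(\xi)^2$ are uncorrelated, with mean $1-1/p$ and second moment at most $3$.
By Chebyshev's inequality, all but an $O(1/D)$ fraction of the $\xi$ are good.

Factoring the symbols one at a time now gives $G=A_0^*A_0$, where $A_0$ has at most $2\epsilon N_p$ rows for large $p$.
Indeed, we take a scaled orthonormal basis for the range of the projection when $\xi$ is good, and the full square root of $G(\xi)$ otherwise.
The numbers $V_i(\xi)$ are rational, so goodness can be decided exactly.
Stack the real and imaginary parts of $A_0$.
This preserves the norm of the image of every real vector, and for a real matrix, it suffices to test $\delta_s$ on real vectors.
Computing the entries to accuracy $N_p^{-2}$ yields a rational matrix $A_1$ with at most $4\epsilon N_p$ rows, and by \eqref{eq.gram}, it has $\delta_s(A_1)\leq2\epsilon$ for $s\leq p^{(1-\epsilon)d}$.
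The computation takes time $N_p^{O(1)}$ with absolute implied constants.

Given a large $N$, take the largest prime $p$ with $N_p\leq N$.
Then $N=O(N_p)$ by Bertrand's postulate.
Form the block-diagonal matrix with $\lceil N/N_p\rceil$ copies of $A_1$, and keep its first $N$ columns.
Neither operation increases $\delta_s$.
Thus there is a computable $N_0(\epsilon)$ such that for all $N\geq N_0(\epsilon)$, we obtain $A\in\mathbb{Q}^{m\times N}$ with
\[
m\leq8\epsilon N
\qquad\text{and}\qquad
\delta_s(A)\leq2\epsilon\quad\text{for all } s\leq N^{1-2\epsilon}.
\]
Finally, on input $N$, spend $N$ steps computing $N_0(1/2),N_0(1/3),\ldots$ in order, and use the smallest $\epsilon$ for which $N_0(\epsilon)$ has been computed and is at most $N$.
(Output the identity matrix if there is none.)
This $\epsilon$ tends to zero as $N\to\infty$.
\end{proof}

\section{Proof of Lemma~\ref{lem.decomposition}}

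In this section, $\epsilon$, $d$, $r$ and $\cW$ are fixed and $p$ is large.
We start with an incidence estimate for lines in the directions $v_y$.

\begin{lemma}
\label{lem.incidence}
There exists $K=O(p^{1-1/d})$ such that for every nonempty $S\subseteq\cP$ with $|S|\leq p^{d-2}$, there are $f\in S$ and $E\subseteq\Fp$ with $|E|<d$ and
\[
\sum_{y\in\Fp\setminus E}\big(|S\cap(f+\Fp v_y)|-1\big)\leq K.
\]
\end{lemma}

\begin{proof}
Let $q$ be the least positive integer with $q^{d-1}>d\cdot d!\cdot p^{d-2}$.
Then $q=O(p^{1-1/d})$, and in particular $dq<p$.
For $Q\in\Fp[z,t_0,\ldots,t_{d-2}]$ and $f\in\cP$, write
\[
Q[f]:=Q(z,f,f',\ldots,f^{(d-2)})\in\Fp[z].
\]
If $Q$ has total degree at most $q$, then $Q[f]$ has degree less than $dq$.
Such $Q$ form a space of dimension at least $q^d/d!>dq|S|$, so some nonzero $Q$ of degree at most $q$ satisfies $Q[f]=0$ for all $f\in S$.
Take one of least degree.
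It must involve some $t_j$, and we take the largest such $j$.
The polynomial $\partial Q/\partial t_j$ is nonzero because $q<p$, so by minimality, there is $f\in S$ with $(\partial Q/\partial t_j)[f]\neq0$.
For this $f$, define a linear map $\Psi\colon\cP\to\Fp[z]$ by
\[
\Psi g:=\sum_{i=0}^jc_ig^{(i)},
\qquad
c_i:=\frac{\partial Q}{\partial t_i}[f].
\]
Then $c_j\neq0$, and every $c_i$ and every $\Psi g$ has degree less than $dq$.

Put $u_y:=|S\cap(f+\Fp v_y)|$ and $e:=d-1-j\geq1$.
We claim that
\begin{equation}
\label{eq.vanishing}
(z-y)^{eu_y}\quad\text{divides}\quad\Psi v_y.
\end{equation}
Consider $Q[f+\beta v_y]$ as a polynomial in $\beta$ and $z-y$.
Each of $v_y,v_y',\ldots,v_y^{(j)}$ is divisible by $(z-y)^e$, so the coefficient of $(z-y)^a$ has degree at most $a/e$ in $\beta$.
This coefficient vanishes at $u_y$ values of $\beta$, and so it is identically zero when $a<eu_y$.
Since $\Psi v_y$ is the coefficient of $\beta$ in $Q[f+\beta v_y]$, the claim follows.

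If $c_j(y)\neq0$, then $\Psi v_y$ vanishes to order exactly $e$ at $y$, and \eqref{eq.vanishing} forces $u_y=1$.
Hence $u_y>1$ for fewer than $dq$ values of $y$.
Since $dq<p$, this also shows that $\Psi\neq0$.
Any $d$ of the $v_y$ span $\cP$, so $E:=\{y:\Psi v_y=0\}$ has fewer than $d$ members.

Now consider the Wronskian of a basis of $\Psi(\cP)$, which is independent of the basis up to a nonzero scalar and has degree at most $d^2q$.
It is nonzero: for a monic basis with distinct degrees, its leading coefficient is the Vandermonde determinant of those degrees, which are all less than $p$.
For $y\notin E$, we may include $\Psi v_y$ in the basis, and then \eqref{eq.vanishing} shows that the Wronskian vanishes to order at least $u_y-d$ at $y$.
Therefore
\[
\sum_{y\notin E}(u_y-1)
\leq\sum_{y\notin E}\max\{u_y-d,0\}+d\cdot|\{y:u_y>1\}|
\leq2d^2q=:K.
\qedhere
\]
\end{proof}

Let $P_S$ denote the projection onto functions supported on $S\subseteq\cP$.
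For a vector-valued function $x$, we write $\|x\|_1:=\sum_f\|x(f)\|$ and $\|x\|_\infty:=\max_f\|x(f)\|$.
The next lemma concerns scalar matrices, and its estimates carry over unchanged to vector-valued functions.

\begin{lemma}
\label{lem.split}
Suppose $|S|\leq p^{d-2}$.
To each $\Omega\subseteq\Fp$ with $|\Omega|\geq p^{1-1/(2d)}$, one can assign a matrix $a_\Omega\in\mathbb{C}^{\cP\times\cP}$ so that
\begin{itemize}
\item[(a)] $\|P_SF_\Omega P_S-a_\Omega-a_\Omega^*\|=O(p^{-1/(4d)})$,
\item[(b)] $\|a_\Omega\|_{1\to1}\leq d(p|\Omega|)^{-1/2}$ and $\|a_\Omega\|_{\infty\to\infty}\leq(p|\Omega|)^{1/2}$, and
\item[(c)] $\sum_c\|a_{\Omega_c}x\|^2\leq d\|x\|^2$ for every $x$ whenever the sets $\Omega_c$ are disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
Repeatedly remove from $S$ the point supplied by Lemma~\ref{lem.incidence}, and list $S$ in the reverse order of removal.
Let $\kappa_y(f)$ count the points of $S\cap(f+\Fp v_y)$ that precede $f$.
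Then each $f\in S$ has a set $E_f$ with $|E_f|<d$ and $\sum_{y\notin E_f}\kappa_y(f)\leq K$.
For each $y$, write $P_S=P_y^0+P_y^1+P_y^2$, where the three terms project onto the points $f\in S$ with
\[
\kappa_y(f)=0,
\qquad
\kappa_y(f)\geq1\text{ and }y\notin E_f,
\qquad
\kappa_y(f)\geq1\text{ and }y\in E_f,
\]
respectively.
Then $\|\sum_yP_y^1\|\leq K$ and $\|\sum_yP_y^2\|\leq d$.
We decompose $P_SF_\Omega P_S$ as the sum of the nine operators
\[
F^{ij}:=|\Omega|^{-1/2}\sum_{y\in\Omega}P_y^iU_yP_y^j,
\qquad i,j\in\{0,1,2\},
\]
and we put $a_\Omega:=F^{02}$.
Its nonzero entries have modulus $(p|\Omega|)^{-1/2}$.
There are at most $p|\Omega|$ of them in each row.
There are at most $d$ in each column, since a line contains at most one point with $\kappa_y=0$.
This gives (b).
Cauchy--Schwarz gives $\|a_\Omega x\|^2\leq\sum_{y\in\Omega}\|P_y^2x\|^2$, which implies (c).

For (a), note that $F^{20}=a_\Omega^*$, and that $F^{00}=0$ because $U_y$ has zero diagonal.
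Since $\|U_y\|\leq1$, Cauchy--Schwarz gives
\[
\|F^{ij}\|\leq|\Omega|^{-1/2}\Big\|\sum_yP_y^i\Big\|^{1/2}\Big\|\sum_yP_y^j\Big\|^{1/2}.
\]
Hence $F^{22}$, $F^{12}$ and $F^{21}$ have norm $O(\sqrt{K/|\Omega|})=O(p^{-1/(4d)})$.
For the remaining terms, put $\|x\|_{(y)}^2:=\sum_{f\in S}(1+\kappa_y(f))|x(f)|^2$.
Along a line in the direction $v_y$, the numbers $1+\kappa_y(f)$ are distinct members of $[p]$, so their reciprocals sum to at most $1+\log p$.
Bounding the entries of $U_y$ by $p^{-1/2}$ and applying Cauchy--Schwarz on each line gives
\[
|\langle x',U_yx\rangle|\leq p^{-1/2}(1+\log p)\|x'\|_{(y)}\|x\|_{(y)}
\]
for $x,x'$ supported on $S$.
Moreover,
\[
\sum_{y\in\Omega}\|P_y^1x\|_{(y)}^2\leq2K\|x\|^2,
\qquad
\sum_{y\in\Omega}\|P_y^0x\|_{(y)}^2\leq|\Omega|\|x\|^2.
\]
Since $K\leq|\Omega|$, it follows that $F^{11}$, $F^{10}$ and $F^{01}$ have norm $O(\sqrt{K/p}\log p)=O(p^{-1/(4d)})$.
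\end{proof}

We say an operator $T$, depending on $p$, has \textbf{degree} $\ell$ if
\[
\|T\|=O(1),
\qquad
\|T\|_{1\to1}=\tilde O(p^{\ell/2}),
\qquad
\|T\|_{\infty\to\infty}=\tilde O(p^{-\ell/2}).
\]
Informally, such an operator multiplies the size of a support by $p^\ell$.

\begin{lemma}
\label{lem.degree}
Fix a compactly supported $C^3$ function $\psi$ on $\mathbb{R}$.
If $|S|\leq p^{d-7}$ and $i\in[r]$, then
\[
Z_iP_S\approx T^-+T^+
\qquad\text{and}\qquad
\psi(V_i)P_S\approx T^0,
\]
where $T^\pm$ has degree $\pm\ell_i$ and $T^0$ has degree $0$.
\end{lemma}

\begin{proof}
We suppress the index $i$.
The set $\Lambda:=\bigcup_y\Fp v_y$ has at most $p^2$ members.
Assume for now only that $|S|\leq p^{d-6}$, apply Lemma~\ref{lem.split} to $S+\Lambda+\Lambda$, and write $a_c:=a_{\Omega_c}$.
Since $F_{\Omega_c}$ moves supports by members of $\Lambda$, we have
\[
\big\|F_{\Omega_c}^kP_S-(a_c+a_c^*)^kP_S\big\|=O(p^{-1/(4d)}),
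\qquad k=1,2.
\]
Thus $ZP_S\approx aP_S+a^*P_S$, where $a:=D^{-1/2}\sum_c\gamma_ca_c$.
Lemma~\ref{lem.split}(c) gives $\|a\|\leq\sqrt d$, and then Lemma~\ref{lem.split}(b) gives the first assertion.
Lemma~\ref{lem.split}(c) also gives $\|D^{-1}\sum_ca_c^2\|\leq d/\sqrt D$, and so
\begin{equation}
\label{eq.V}
VP_S\approx V_SP_S,
\qquad
V_S:=\frac1D\sum_c(a_ca_c^*+a_c^*a_c).
\end{equation}
Here $V_S$ is a self-adjoint scalar matrix whose absolute row and column sums are at most $2d$.

Now suppose $|S|\leq p^{d-7}$.
Put $S_0:=S$, and for $0\leq j\leq D$, put
\[
S_{j+1}:=S_j\cup\Big\{f:\sum_{g\in S_j}|V_{S_j}(f,g)|\geq1/D\Big\}.
\]
Each step multiplies the size by at most $1+2dD$, so all of these sets have size at most $p^{d-6}$.
Write $P_j:=P_{S_j}$.
By \eqref{eq.V} and the Schur test, $\|VP_j\|=O(1)$ and $(I-P_{j+1})VP_j\approx0$, uniformly in $j$.
Therefore
\[
(I-P_j)VP_j\approx(P_{j+1}-P_j)V(P_j-P_{j-1}),
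\qquad j\in[D].
\]
The operators on the right occupy disjoint sets of rows and disjoint sets of columns, so their sum has norm $O(1)$.
The commutator $VP_j-P_jV$ is the left-hand side minus its adjoint.
It follows that $\theta:=D^{-1}\sum_{j=1}^DP_j$ satisfies $V\theta\approx\theta V$.
With $V':=V_{S_D}$, the adjoint of \eqref{eq.V} gives $\theta V\approx\theta V'$, and so $V\theta\approx\theta V'$.

Write $\psi(t)=\int\hat\psi(\omega)e^{\ii\omega t}\,d\omega$, where $\hat\psi(\omega)=O((1+|\omega|)^{-3})$.
Differentiating $e^{\ii\omega V}\theta e^{-\ii\omega V'}$ in $\omega$ shows that $\|e^{\ii\omega V}\theta-\theta e^{\ii\omega V'}\|\leq|\omega|\|V\theta-\theta V'\|$.
Since $\theta P_S=P_S$, we conclude that
\[
\psi(V)P_S\approx\theta\psi(V')P_S\approx\theta\int_{-D}^D\hat\psi(\omega)e^{\ii\omega V'}\,d\omega\;P_S.
\]
The last operator has degree $0$, because for $|\omega|\leq D$, the $\ell_1$ and $\ell_\infty$ operator norms of $e^{\ii\omega V'}$ are at most $e^{2dD}=\tilde O(1)$.
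\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.decomposition}]
In this proof, a vector means a family indexed by $p$ with norm $O(1)$, and we identify $x$ with $x'$ when $x\approx x'$.
Operators of norm $O(1)$ respect this identification.
This is only a bookkeeping device: we perform a bounded number of explicit operations on the given vector, so the resulting constants are uniform and computable.

Put $\tau:=1/(4dr)$, and note that each $\ell_i$ lies in $\tau\mathbb{Z}$.
For $h\in\tau\mathbb{Z}$, let $\cN_h$ be the linear space of vectors that have a representative with
\[
\|x\|_1=\tilde O(p^{h/2})
\qquad\text{and}\qquad
\|x\|_\infty=\tilde O(p^{-(h-\tau)/2}).
\]
Then $\cN_h=0$ for $h<0$, and an operator of degree $\ell$ maps $\cN_h$ into $\cN_{h+\ell}$.
If $|h-h'|>\tau$, then by H\"older's inequality, such representatives from $\cN_h$ and $\cN_{h'}$ have inner product $\tilde O(p^{-\tau/2})$.
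In particular, a sum of spaces $\cN_h$ is direct when their indices differ pairwise by more than $\tau$.

Discarding the entries of norm less than $p^{-(h+1)/2}$ shows that each member of $\cN_h$ has a representative supported on at most $p^{h+1}$ points.
By Lemma~\ref{lem.degree}, every compactly supported $C^3$ function of $V_i$ therefore preserves $\cN_h$ for $h\leq d-8$.
Fix such a function $\psi$ that is supported in $(0,\infty)$ and equals $1$ on $[1/4,4]$, and define
\[
\cL_h:=\{x\in\cN_h:\psi(V_i)x=x\text{ for all }i\in[r]\}.
\]
Then $\Phi\cN_h\subseteq\cL_h$ for $h\leq d-8$.

Suppose $h\leq d-10$ and $x\in\cL_h$.
With $\tilde\psi(t):=\psi(t)/\sqrt t$, we have the exact identity $X_i\psi(V_i)=\tilde\psi(V_i)Z_i$.
Applying this to a sparse representative of $x$ and using Lemma~\ref{lem.degree} gives $X_ix\in\cN_{h-\ell_i}\oplus\cN_{h+\ell_i}$.
Each $\psi(V_j)$ fixes $X_ix$ and preserves both summands, so it fixes both components.
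Thus we obtain linear maps
\[
X_i^\pm\colon\cL_h\to\cL_{h\pm\ell_i}
\qquad\text{with}\qquad
X_i=X_i^-+X_i^+\quad\text{on }\cL_h.
\]
For $i\neq j$, the four numbers $\pm\ell_i\pm\ell_j$ differ pairwise by more than $\tau$.
Comparing components in $X_i^2=I$ and $X_iX_j=X_jX_i$ shows that on $\cL_h$ with $h\leq d-12$,
\begin{equation}
\label{eq.relations}
(X_i^\pm)^2=0,
\qquad
X_i^+X_i^-+X_i^-X_i^+=I,
\qquad
X_i^\sigma X_j^{\sigma'}=X_j^{\sigma'}X_i^\sigma
\end{equation}
for all $i\neq j$ and all signs $\sigma,\sigma'$.

Say $x\in\cL_h$ has \textbf{type} $B\subseteq[r]$ if $X_i^+x=0$ for $i\in B$ and $X_i^-x=0$ for $i\notin B$.
The following facts hold for $h,h'\leq d-14$.
\begin{itemize}
\item[(i)]
Every $x\in\cL_h$ is a sum of members of $\cL_h$, one of each type.
Indeed, by \eqref{eq.relations}, the two terms of $x=X_i^+X_i^-x+X_i^-X_i^+x$ are killed by $X_i^+$ and $X_i^-$, respectively, and both inherit any relation $X_j^\sigma x=0$ with $j\neq i$.
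Apply this for $i=1,\ldots,r$ in turn.
\item[(ii)]
If $x\in\cL_h$ has type $B$, then $X_ix$ has type $B\triangle\{i\}$, again by \eqref{eq.relations}.
It lies in $\cL_{h-\ell_i}$ if $i\in B$, and in $\cL_{h+\ell_i}$ otherwise.
\item[(iii)]
If $x\in\cL_h$ and $x'\in\cL_{h'}$ have different types, then $\langle x',Tx\rangle\approx0$ for every contraction $T$ on $\cW$.
Since $T$ preserves each $\cN_h$, this is clear when $|h-h'|>\tau$.
Otherwise, take $i$ in exactly one of the two types and write $\langle x',Tx\rangle=\langle X_ix',TX_ix\rangle$.
By (ii), the indices now differ by at least $2\ell_i-\tau>\tau$.
\end{itemize}

Now let $x$ be as in the statement.
For each positive $h\in\tau\mathbb{Z}$ with $h\leq(1-\epsilon)d+2$, let $x^h$ be the restriction of $x$ to the points where $p^{-h}<\|x(f)\|^2\leq p^{-(h-\tau)}$.
Then $x^h\in\cN_h$, and the remaining part of $x$ has norm at most $p^{-1/2}$.
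Write $\ell(B):=\sum_{i\in B}\ell_i$.
By (i) and (ii),
\[
\Phi x^h=\sum_BX_Bx_B^h,
\qquad
\text{where $x_B^h\in\cL_{h-\ell(B)}$ has type $\emptyset$.}
\]
The terms with $|B|>d$ vanish, since then $h-\ell(B)<0$.
If $|B|\leq d$ and $|C|\leq|B|+\epsilon d/3$, then $\ell(B)\geq2|B|-1/2$, and since $\epsilon d\geq50$,
\[
h-\ell(B)+\ell(C)\leq(1-\epsilon)d+\tfrac52+\tfrac23\epsilon d\leq d-14.
\]
So $X_Cx_B^h$ has type $C$ by (ii).
By (iii), the vectors $x_B:=\sum_hx_B^h$ have the required properties.
\end{proof}

\section{Proof of Lemma~\ref{lem.gadget}}

We first treat a single round of the composition.

\begin{lemma}
\label{lem.mod4}
There are absolute constants $C_1>0$ and $c_1\in(0,1)$ such that the following holds.
Let $\nu$ be a positive multiple of $6$, let $X_1,\ldots,X_\nu$ be any commuting reflections, and let $\cS$ be a subset of the unit ball.
If $\|X_B\|_\cS\leq4^{-\nu}$ whenever $1\leq|B|\leq\nu/3$, then
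\[
\bigg\|\prod_{a=1}^\nu\frac{I+\ii X_a}{\sqrt2}\bigg\|_\cS\leq C_1e^{-c_1\nu}.
\]
\end{lemma}

\begin{proof}
The product equals $U^2$, where
\[
U:=\prod_{a=1}^\nu U^{(a)},
\qquad
U^{(a)}:=\cos(\pi/8)I+\ii\sin(\pi/8)X_a.
\]
Expand $U=\sum_B\beta_BX_B$.
The numbers $|\beta_B|^2$ give the distribution of a random set that contains each $a$ independently with probability $\sin^2(\pi/8)<0.15<1/6$.
By Hoeffding's inequality, $\sigma:=\sum_{|B|\geq\nu/6}|\beta_B|^2$ is exponentially small in $\nu$.

Let $\tilde U:=\sum_{|B|<\nu/6}\beta_BX_B$.
Sorting the other sets $B$ by their $(\nu/6)$-th smallest member gives
\[
U-\tilde U=\sum_{a=1}^\nu U^{(\nu)}\cdots U^{(a+1)}w_a,
\]
where $w_a$ collects the terms of $U^{(a)}\cdots U^{(1)}$ that have degree exactly $\nu/6$ and involve $X_a$.
Let $\sigma_a$ be the sum of the squared moduli of the coefficients of $w_a$, so that $\sum_a\sigma_a=\sigma$.
The polynomial $w_a^*w_a$ has degree at most $\nu/3$ and constant term $\sigma_a$, and its coefficients have $\ell_1$ norm at most $2^\nu\sigma_a$.
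Hence $\|w_av\|^2\leq2\sigma_a$ for $v\in\cS$.
Since each $U^{(a)}$ is unitary, it follows that $\|(U-\tilde U)v\|\leq\sqrt{2\nu\sigma}$.
The same bound holds for $U^*-\tilde U^*$.
For $v,v'\in\cS$, we obtain
\[
\langle v',U^2v\rangle=\langle U^*v',Uv\rangle=\langle v',\tilde U^2v\rangle+O(\sqrt{\nu\sigma}).
\]
Finally, $\tilde U^2$ has degree less than $\nu/3$, and its coefficients have $\ell_1$ norm at most $2^\nu$.
Its constant term is within $\sigma$ of $\sum_B\beta_B^2=2^{-\nu/2}$.
Therefore $\|\tilde U^2\|_\cS\leq\sigma+2^{-\nu/2}+2^{-\nu}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.gadget}]
For (a), consider a gadget of depth $j$ on its own inputs.
Let $\Theta$ project onto weight $0$, let $\Pi$ project onto the weights between $(1\pm n^{-1/3})^j2^{-j}n_1\cdots n_j$, and let $\eta_j$ denote the resulting value of $\|(I-\Pi)Y\Theta\|$.
Then $\eta_0=0$.
For $j\geq1$, let $\Theta_a$ and $\Pi_a$ be the corresponding projections for the constituent gadgets $Y_a$ of depth $j-1$.
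In the notation of Definition~\ref{def.gadget},
\[
W\Theta=\bigotimes_{a=1}^{n_j}\frac{\Theta_a+\ii Y_a\Theta_a}{\sqrt2}.
\]
Replace each $Y_a\Theta_a$ by $\Pi_aY_a\Theta_a$.
The factors remain contractions since $\Pi_a\Theta_a=0$, so this changes the product by at most $n_j\eta_{j-1}$ in norm.
The new product expands as $2^{-n_j/2}$ times a sum of contractions with orthogonal ranges, one for each $B\subseteq[n_j]$.
The terms with $||B|-n_j/2|\leq n^{-1/3}n_j/2$ map into the range of $\Pi$.
By Hoeffding's inequality, the others form a fraction at most $2\exp(-n^{1/3}/2)$ of all terms.
The same reasoning applies to $W^*$, and so
\[
\eta_j\leq n_j\eta_{j-1}+2\exp(-n^{1/3}/4).
\]
For large $n$, this gives $\eta_L\leq\eta$, and $(1\pm n^{-1/3})^L\in[1-\zeta,1+\zeta]$.
This proves (a).

For (b), put $t_j:=3^{j-L}g\,n_{j+1}\cdots n_L$, so that $t_0=3^{-L}gb$ and $t_L=g$.
Consider the gadgets of depth $j$ that occur within $Y_1,\ldots,Y_c$.
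We show by induction on $j$ that every nonempty product of at most $t_j$ distinct such gadgets has $\cS$-seminorm at most $e^{-c_1n_j/2}$.
The case $j=0$ follows from the hypothesis, and the case $j=L$ gives (b) for large $n$.

Take a product of $k\leq t_j$ gadgets of depth $j\geq1$.
It is a sum of $2^k$ operators of the form $TW_1^{\pm1}\cdots W_k^{\pm1}$, where $T$ is a contraction on the auxiliary factors.
Each $W_1^{\pm1}\cdots W_k^{\pm1}$ has the form in Lemma~\ref{lem.mod4}, where the reflections are $\nu:=kn_j$ gadgets of depth $j-1$, up to sign.
We have
\[
\nu/3\leq t_{j-1}
\qquad\text{and}\qquad
\nu\leq g\,n_j\cdots n_L=g\,n_{j-1}/n.
\]
In particular, $e^{-c_1n_{j-1}/2}\leq4^{-\nu}$ for large $n$, so the induction hypothesis allows us to apply Lemma~\ref{lem.mod4}.
Since $T^*\cS\subseteq\cS$, the product has $\cS$-seminorm at most $2^kC_1e^{-c_1kn_j}\leq e^{-c_1n_j/2}$.
\end{proof}

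\section{Proof of Lemma~\ref{lem.estimate}}

In this section, constants in $O(\cdot)$ depend only on $\epsilon$, while $o(1)$ denotes a quantity that tends to zero at a computable rate as $p\to\infty$ with $\epsilon$ and $n$ fixed.
We apply Lemma~\ref{lem.gadget} with $g:=\rho J$.
By Definition~\ref{def.gram},
\begin{equation}
\label{eq.params}
J\lambda=4d,
\qquad
b\leq\frac{\epsilon d}{10},
\qquad
t:=3^{-L}gb=4\rho(2/3)^Ld\leq\frac{\epsilon d}{10}.
\end{equation}
Each $k_i$ is polynomial in $n$, so we may take $n$ large enough that
\begin{equation}
\label{eq.largen}
d\geq50/\epsilon,
\qquad
2\zeta\lambda g\leq\frac{\epsilon d}{10},
\qquad
\eta\leq(k_1\cdots k_g)^{-1}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem.estimate}]
We first transfer the problem to a model in which the basic reflections are bit flips.
Let $\mathcal{F}$ be the tensor product of $\cK$ with the space that has orthonormal basis $\{e_C\}_{C\subseteq[r]}$, and define
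\[
\iota\colon\mathcal{F}\to\cK,
\qquad
\iota(e_C\otimes x'):=X_Cx'.
\]
This map intertwines the $a$-th bit flip with $X_a$, and it commutes with operators on $\cW$.
Define $Y_{ij}$ and $M_i$ on $\mathcal{F}$ by using the bit flips as inputs.
Then $\iota Y_{ij}=Y_{ij}\iota$ and $\iota M_i=M_i\iota$.

Take the vectors $x_B$ from Lemma~\ref{lem.decomposition}, and put $u:=\sum_Be_B\otimes x_B$, so that $\iota u=\Phi x+o(1)$.
Say $v\in\mathcal{F}$ has \textbf{excess} at most $e$ if $v=Tu$, where $T$ is independent of $p$, acts only on the bits and on $\cW$, and raises weights by at most $e$.
Call $v$ \textbf{admissible} if it has excess at most $\epsilon d/3$.
Such a vector is supported on weights at most $2d$.
It has the form $\sum_{B,C}e_C\otimes T_{CB}x_B$, where $|C|\leq|B|+\epsilon d/3$ and $T_{CB}$ acts on $\cW$.
Hence Lemma~\ref{lem.decomposition} gives
\begin{equation}
\label{eq.isometry}
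\langle\iota v',\iota v\rangle=\langle v',v\rangle+o(1)
\qquad\text{for admissible }v,v'.
\end{equation}
In particular, $\|u\|\leq1+o(1)$.

Next, we analyze $M_i$ on $\mathcal{F}$.
Let $\Theta_{ij}$ and $\Pi_{ij}$ be the projections of Lemma~\ref{lem.gadget}(a) on the inputs of $Y_{ij}$, and put
\[
Q_{ij}:=I-\Theta_{ij},
\qquad
\alpha_{ij}:=\Theta_{ij}Y_{ij}\Pi_{ij},
\qquad
R_i:=\frac{1}{\sqrt{k_i}}\sum_j\Gamma_{ij}\alpha_{ij}.
\]
Operators with different values of $i$ commute, and $R_i$ lowers weights by an amount in $[(1-\zeta)\lambda,(1+\zeta)\lambda]$.
Since $\alpha_{ij}^2=0$, anticommutation gives
\[
R_i^2=0,
\qquad
R_iR_i^*+R_i^*R_i=\frac1{k_i}\sum_j(\alpha_{ij}\alpha_{ij}^*+\alpha_{ij}^*\alpha_{ij}).
\]
Here $(1-\eta^2)\Theta_{ij}\preceq\alpha_{ij}\alpha_{ij}^*\preceq\Theta_{ij}$ and $0\preceq\alpha_{ij}^*\alpha_{ij}\preceq Q_{ij}$.
In particular, $\|R_i\|\leq1$.
Lemma~\ref{lem.gadget}(a) also gives
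\[
\|Y_{ij}\Theta_{ij}-\alpha_{ij}^*\|\leq\eta,
\qquad
\|Y_{ij}Q_{ij}-\alpha_{ij}-Q_{ij}Y_{ij}Q_{ij}\|\leq\eta.
\]
Suppose $v$ is supported on weights at most $2d$.
Then $v$ lies in the sum of those joint eigenspaces of $\{Q_{ij}\}_j$ on which at most $2d$ of the $Q_{ij}$ are nonzero.
Each of these eigenspaces is preserved by $\Gamma_{ij}Q_{ij}Y_{ij}Q_{ij}$, $\alpha_{ij}\alpha_{ij}^*$ and $\alpha_{ij}^*\alpha_{ij}$.
Since $\eta\leq1/k_i$, we conclude that each of the vectors
\begin{equation}
\label{eq.three}
\frac{1}{\sqrt{k_i}}\sum_j\Gamma_{ij}Y_{ij}Q_{ij}v-R_iv,
\qquad
(M_i-R_i-R_i^*)v,
\qquad
(R_iR_i^*+R_i^*R_i-I)v
\end{equation}
has norm $O(d/\sqrt{k_i})\|v\|$.

We now decompose $\iota u$.
Suppose $v$ has excess at most $\epsilon d/10$ and $\|v\|\leq\|u\|$.
By \eqref{eq.three} and $R_i^2=0$, the vector $v-M_iR_iv-R_iR_i^*v$ has norm $O(d/\sqrt{k_i})=O(1/d)$.
It has excess at most $\epsilon d/10+b$, so it is admissible, and \eqref{eq.isometry} gives
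\[
\iota v=M_i\,\iota R_iv+\iota R_iR_i^*v+O(1/d)+o(1).
\]
Apply this for $i=1,\ldots,g$ in turn, starting from $u$.
Each step increases the excess by at most $2\zeta\lambda$, so the excess stays at most $\epsilon d/10$ by \eqref{eq.largen}.
Since the $M_i$ are unitary on $\cK$, we obtain
\[
\Phi x=\sum_{E\subseteq[g]}M_E\,\iota u_E+O(1/d)+o(1),
\qquad
u_E:=\prod_{i\notin E}R_iR_i^*\prod_{i\in E}R_i\;u.
\]
Observe that $R_iu_E=0$ for every $i$.
Also, $u$ is supported on weights at most $d$, and so $u_E=0$ whenever $|E|\geq J/2=2d/\lambda$.
Consequently,
\[
\langle\Phi x,M_H\Phi x\rangle
=\sum_{|E|,|E'|<J/2}\langle\iota u_{E'},M_{H\triangle E\triangle E'}\,\iota u_E\rangle+O(1/d)+o(1).
\]
There are $O(1)$ terms, and each set $H\triangle E\triangle E'$ is nonempty because $|H|\geq J$.
Call $v\in\mathcal{F}$ a \textbf{root} if it has excess at most $\epsilon d/10$, norm at most $\|u\|$, and $R_iv=0$ for all $i$.
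It remains to show that
\begin{equation}
\label{eq.roots}
\langle\iota v',M_{H'}\,\iota v\rangle=O(1/d)+o(1)
\qquad
\text{for roots $v,v'$ and nonempty $H'\subseteq[g]$.}
\end{equation}

To this end, fix $i$, and suppose $v$ and $v'$ satisfy the same bounds on excess and norm as a root, with $R_iv=R_iv'=0$ for this $i$.
Let $U$ be a unitary on $\cK$ that commutes with $\Gamma_{ij}Y_{ij}$ for every $j$.
We claim that
\begin{equation}
\label{eq.peel}
\langle\iota v',UM_i\,\iota v\rangle
=\frac1{\sqrt{k_i}}\sum_j\langle\iota\Theta_{ij}v',U\Gamma_{ij}Y_{ij}\,\iota\Theta_{ij}v\rangle+O(d/\sqrt{k_i})+o(1).
\end{equation}
Indeed, substitute $\Theta_{ij}=I-Q_{ij}$ on the right and expand.
The terms with no $Q_{ij}$ sum to the left-hand side.
The terms with $Q_{ij}$ only on $v$ sum to
\[
-\Big\langle\iota v',\,U\iota\,\frac1{\sqrt{k_i}}\sum_j\Gamma_{ij}Y_{ij}Q_{ij}v\Big\rangle,
\]
which is $O(d/\sqrt{k_i})+o(1)$ by \eqref{eq.isometry}, \eqref{eq.three} and $R_iv=0$.
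The terms with $Q_{ij}$ only on $v'$ are treated in the same way after moving $\Gamma_{ij}Y_{ij}$ to the other side.
By \eqref{eq.isometry}, the remaining terms contribute at most
\[
\frac1{\sqrt{k_i}}\sum_j\|Q_{ij}v'\|\|Q_{ij}v\|+o(1)
\leq\frac{2d}{\sqrt{k_i}}\|v'\|\|v\|+o(1).
\]
This proves \eqref{eq.peel}.

Now let $v$ and $v'$ be roots, and apply \eqref{eq.peel} for each $i\in H'$ in increasing order, with $U$ collecting the factors that belong to the other members of $H'$.
This is legitimate because the projections introduced at earlier stages commute with $R_i$ and increase neither excess nor norm.
The error at stage $i$ is multiplied by at most $\sqrt{k_1\cdots k_{i-1}}=\sqrt{k_i}/d^2$, so
\begin{equation}
\label{eq.expanded}
\langle\iota v',M_{H'}\,\iota v\rangle
=\Big(\prod_{i\in H'}k_i\Big)^{-1/2}\sum_{\mathbf j}\Big\langle\iota v'_{\mathbf j},\prod_{i\in H'}\Gamma_{ij_i}\prod_{i\in H'}Y_{ij_i}\,\iota v_{\mathbf j}\Big\rangle+O(1/d)+o(1).
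\end{equation}
Here $\mathbf j$ ranges over $\prod_{i\in H'}[k_i]$, we write $v_{\mathbf j}:=\prod_{i\in H'}\Theta_{ij_i}v$, and $v'_{\mathbf j}$ is defined similarly.

Fix $\mathbf j$, and let $\cS$ consist of the vectors $\frac12T\iota v_{\mathbf j}$ and $\frac12T\iota v'_{\mathbf j}$, where $T$ ranges over the contractions on $\cW$.
For large $p$, this is a subset of the unit ball.
Let $B$ be a nonempty set of at most $t$ inputs of the gadgets $\{Y_{ij_i}\}_{i\in H'}$.
All of the corresponding bits are zero in $Tv_{\mathbf j}$ and $Tv'_{\mathbf j}$.
Flipping the bits in $B$ therefore takes any one of these vectors to a vector that is orthogonal to all of them.
The flipped vector has excess at most $\epsilon d/10+t$, so it is admissible by \eqref{eq.params}.
Thus \eqref{eq.isometry} gives $\|X_B\|_\cS=o(1)$, where uniformity in $T$ follows from linearity because $\cW$ does not depend on $p$.
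For large $p$, this is at most $e^{-n_0}$, and Lemma~\ref{lem.gadget}(b) shows that each inner product on the right of \eqref{eq.expanded} has modulus at most $4\eta$.
By \eqref{eq.largen}, their total contribution is at most $4\eta\sqrt{k_1\cdots k_g}=O(1/d)$.
This proves \eqref{eq.roots}, and the lemma follows by taking $p$ large enough that the accumulated $o(1)$ terms are at most $1/d$.
\end{proof}

\begin{thebibliography}{WW}

\bibitem{BandeiraDMS:13}
A.\ S.\ Bandeira, E.\ Dobriban, D.\ G.\ Mixon, W.\ F.\ Sawin,
Certifying the restricted isometry property is hard,
IEEE Trans.\ Inform.\ Theory 59 (2013) 3448--3450.

\bibitem{BandeiraFMM:16}
A.\ S.\ Bandeira, M.\ Fickus, D.\ G.\ Mixon, J.\ Moreira,
Derandomizing restricted isometries via the Legendre symbol,
Constr.\ Approx.\ 43 (2016) 409--424.

\bibitem{BandeiraMM:17}
A.\ S.\ Bandeira, D.\ G.\ Mixon, J.\ Moreira,
A conditional construction of restricted isometries,
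Int.\ Math.\ Res.\ Not.\ (2017) 372--381.

\bibitem{BaraniukDDW:08}
R.\ Baraniuk, M.\ Davenport, R.\ DeVore, M.\ Wakin,
A simple proof of the restricted isometry property for random matrices,
Constr.\ Approx.\ 28 (2008) 253--263.

\bibitem{BoppanaHLV:16}
R.\ Boppana, J.\ H{\aa}stad, C.\ H.\ Lee, E.\ Viola,
Bounded independence vs.\ moduli,
RANDOM 2016.

\bibitem{BourgainDFKK:11}
J.\ Bourgain, S.\ Dilworth, K.\ Ford, S.\ Konyagin, D.\ Kutzarova,
Explicit constructions of RIP matrices and related problems,
Duke Math.\ J.\ 159 (2011) 145--185.

\bibitem{Candes:08}
E.\ J.\ Cand\`es,
The restricted isometry property and its implications for compressed sensing,
C.\ R.\ Acad.\ Sci.\ Paris, Ser.\ I 346 (2008) 589--592.

\bibitem{CandesRT:06}
E.\ J.\ Cand\`es, J.\ Romberg, T.\ Tao,
Robust uncertainty principles:\ Exact signal reconstruction from highly incomplete frequency information,
IEEE Trans.\ Inform.\ Theory 52 (2006) 489--509.

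\bibitem{CandesT:06}
E.\ J.\ Cand\`es, T.\ Tao,
Near-optimal signal recovery from random projections:\ Universal encoding strategies?,
IEEE Trans.\ Inform.\ Theory 52 (2006) 5406--5425.

\bibitem{ClumM:19}
C.\ Clum, D.\ G.\ Mixon,
Derandomized compressed sensing with nonuniform guarantees for $\ell_1$ recovery,
arXiv:1912.12045.

\bibitem{DeVore:07}
R.\ A.\ DeVore,
Deterministic constructions of compressed sensing matrices,
J.\ Complexity 23 (2007) 918--925.

\bibitem{Donoho:06}
D.\ L.\ Donoho,
Compressed sensing,
IEEE Trans.\ Inform.\ Theory 52 (2006) 1289--1306.

\bibitem{EllenbergSZ:16}
J.\ S.\ Ellenberg, J.\ Solymosi, J.\ Zahl,
New bounds on curve tangencies and orthogonalities,
arXiv:1509.05821.

\bibitem{FordKS:22}
K.\ Ford, D.\ Kutzarova, G.\ Shakan,
Explicit RIP matrices:\ An update,
Acta Math.\ Hungar.\ 168 (2022) 509--515.

\bibitem{GuruswamiK:16}
V.\ Guruswami, S.\ Kopparty,
Explicit subspace designs,
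Combinatorica 36 (2016) 161--185.

\bibitem{GuruswamiLR:10}
V.\ Guruswami, J.\ R.\ Lee, A.\ Razborov,
Almost Euclidean subspaces of $\ell_1^N$ via expander codes,
Combinatorica 30 (2010) 47--68.

\bibitem{HugelRS:14}
M.\ H\"ugel, H.\ Rauhut, T.\ Strohmer,
Remote sensing via $\ell_1$-minimization,
Found.\ Comput.\ Math.\ 14 (2014) 115--150.

\bibitem{Indyk:07}
P.\ Indyk,
Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$,
STOC 2007, 615--620.

\bibitem{KalevT:22}
I.\ Kalev, A.\ Ta-Shma,
Unbalanced expanders from multiplicity codes,
RANDOM 2022.

\bibitem{KummerleM:26}
C.\ K\"ummerle, D.\ G.\ Mixon,
Explicit restricted isometries with $k=m^{2/3-o(1)}$,
arXiv:2611.14475.

\bibitem{Rao:23}
S.\ Rao,
Satisfying the restricted isometry property with the optimal number of rows and slightly less randomness,
arXiv:2311.07889.

\bibitem{Tao:07}
T.\ Tao,
Open question:\ deterministic UUP matrices,
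\url{https://terrytao.wordpress.com/2007/07/02/open-question-deterministic-uup-matrices/}

\bibitem{Zahl:18}
J.\ Zahl,
Counting higher order tangencies for plane curves,
arXiv:1807.06580.

\end{thebibliography}
\end{document}
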